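\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\mypara}[1]{\medskip\noindent{\bf #1}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}

\begin{document}

\title{Hypergraph minimum cuts without randomness,\\ or without maximum flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $H=(V,E)$ be a hypergraph with $n=|V|$ and $p=\sum_{e\in E}|e|$.
Chekuri and Xu computed a hypercactus representation of all its minimum
cuts deterministically in $O(np+n^2\log n)$ time. The almost-linear-time
algorithms found since then, even for one minimum cut, use both randomness
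and a general maximum flow algorithm. We prove the following for
hypergraphs of arbitrary rank.
\begin{itemize}
\item A minimum cut and a hypercactus representation can be computed
\emph{deterministically} in $p^{1+o(1)}$ time for polynomially bounded
integer capacities. The same holds for Steiner minimum cuts. For capacities
at most $C$, the algorithm is a reduction to maximum flow instances of
total size $p\log^{O(1)}(pC)$.
\item A minimum cut of an uncapacitated hypergraph can be found with high
probability in $p\log^{O(1)}p$ time by an augmenting path algorithm.
\end{itemize}
\end{abstract}

\section{Introduction}
A hypergraph $H=(V,E)$ has a finite set of vertices and a multiset of
edges, each of which is a subset of $V$. We write $n=|V|$, $m=|E|$ and
$p=\sum_{e\in E}|e|$. The largest size of an edge is the \emph{rank}, and
we place no bound on it. Each edge has a capacity $c(e)$. For
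$X\subseteq V$, let $\delta(X)$ be the set of edges that meet $X$ without
being contained in it, and let $f(X)$ be their total capacity. Given a set
$T\subseteq V$ of at least two \emph{terminals}, put
\[
\lambda=\min\{f(X) : \emptyset\ne X\cap T\ne T\}.
\]
A set attaining this minimum is a (Steiner) \emph{mincut}. The case $T=V$
gives the \emph{global} mincuts.

For graphs, a global mincut can be found in near-linear time. Karger
\cite{Karger} showed this with randomness, and Henzinger, Li, Rao and Wang
\cite{HLRW} without it. The cactus that represents all global mincuts also
has a fast deterministic construction \cite{HHS2}. Li and Panigrahi
\cite{LP} introduced isolating cuts and used them to reduce Steiner mincut
deterministically to polylogarithmically many maximum flows. Ding and Li
\cite{DL} made the overhead of this reduction near-linear.

For hypergraphs, vertex orderings give a global mincut in
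$O(np+n^2\log n)$ time \cite{KW,MW,Queyranne}. Chekuri and Xu \cite{CX}
computed a \emph{hypercactus}, which represents all global mincuts, within
the same bound, and in $O(p+\lambda n^2)$ time when $H$ is uncapacitated.
They asked for a faster mincut algorithm, and whether Karger's algorithm
extends to fixed rank. Chekuri and Quanrud \cite{CQ} and Mukhopadhyay and
Nanongkai \cite{MN} then found a mincut with polylogarithmically many
maximum flows, and He, Huang and Saranurak \cite{HHS} did the same for the
Steiner hypercactus. These three algorithms take $p^{1+o(1)}$ time for
polynomially bounded capacities, and all are Monte Carlo. To our knowledge,
$O(np+n^2\log n)$ is still the best deterministic bound when neither rank
nor connectivity is restricted. This leaves two questions.
\begin{itemize}
\item Can almost-linear time be reached without randomness?
\item Can near-linear time be reached, although no such algorithm is known
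for maximum flow?
\end{itemize}

\subsection{Overview of Results}
We answer the first question for one mincut and for all mincuts. We answer
the second for a global mincut of an uncapacitated hypergraph.

\mypara{Deterministic mincut:} The randomized algorithms sample terminals
until one side of a mincut contains exactly one sampled terminal. In
graphs, sampling can be replaced by a decomposition into well-connected
clusters, because a small cut splits few clusters \cite{LP,DL}. In a
hypergraph one edge can cross any number of clusters. For instance, a heavy
edge containing all of $V$ makes every cut nearly minimum without changing
which cuts are minimum.

Our approach is to delete such edges. One maximum flow selects edges to
which many terminals can send flow, and certifies that none of them lies
inside the side we are looking for. Deleting them changes the cut values,
but that side remains no more expensive than any of its subsets that
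contains a terminal. We then continue at a smaller scale. This gives an
explicit family of polylogarithmically many terminal sets that does the
work of the random samples (Theorem~\ref{thm:family}).

\mypara{All mincuts and hypercactus:} Our main result,
Theorem~\ref{thm:main}, computes a Steiner hypercactus deterministically
from maximum flow instances of total size $p\log^{O(1)}(pC)$, where $C$ is
the largest capacity. With the flow algorithm of van den Brand et al.\
\cite{flow}, the time is $p^{1+o(1)}$ for polynomially bounded $C$. This
improves the bound of \cite{CX} by a factor of almost $n$, and it is optimal
up to $p^{o(1)}$.

\mypara{Near-linear time for uncapacitated hypergraphs:}
Theorem~\ref{thm:near} finds a global mincut in $p\log^{O(1)}p$ time with
high probability. Parallel edges are allowed. We are not aware of an
earlier near-linear bound even for general fixed rank. The main step is a
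sampling lemma: when a flow is $\Delta$ units short of $\lambda$, a suitable
sample of roughly a $1/\Delta$ fraction of the edges contains an augmenting
path.

\subsection{Other Related Work}
Compact representations of hypergraph mincuts are due to Cheng \cite{Cheng}
and to Fleiner and Jord\'an \cite{FJ}. The underlying decomposition theory
is that of Cunningham and Edmonds \cite{CE,Cunningham}. Algorithms for small
rank appear in \cite{FPZ,BCMN}. Among neighboring problems, Gomory--Hu trees
of graphs have a deterministic almost-linear-time algorithm \cite{GH}, and
directed global mincut has recently received a randomized one \cite{FLSW}.

\section{Preliminaries}
Capacities are integers in $[1,C]$, and $H$ is \emph{uncapacitated} if
$C=1$. We assume that the input is connected and that its edges have at
least two vertices. We set $\ell=\max\{24,\lceil\log_2(pC)\rceil\}$ once and
for all, and $\tO$ hides factors $\ell^{O(1)}$. For a function $g$ on edges,
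$g(F)=\sum_{e\in F}g(e)$. The number of edges containing $v$ is $\deg(v)$,
and $\vol(X)=\sum_{v\in X}\deg(v)$.

The hypergraph $H[X]$ has vertex set $X$ and the edges \emph{contained} in
$X$. The components of $X$ are those of $H[X]$, and $X$ is \emph{connected}
if it has one component. If $X'$ is a union of components of $X$, then
$\delta(X')\subseteq\delta(X)$.

An algorithm is \emph{flow-efficient} if it is deterministic, calls maximum
flow on digraphs of total size $\tO(p)$ with integer capacities
$2^{O(\ell)}$, and spends $\tO(p)$ further time.

A set $A\subseteq T$ is \emph{tight} if $A=X\cap T$ for some mincut $X$. The
function $f$ is symmetric, submodular and posimodular. The last two
properties say that $f(X)+f(Y)$ is at least $f(X\cap Y)+f(X\cup Y)$ and at
least $f(X\setminus Y)+f(Y\setminus X)$.

\begin{lemma}\label{lem:uncross}
Let $X$ and $Y$ be mincuts.
\begin{enumerate}
\item[(a)] If some terminal lies in both and some terminal lies in neither,
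then $X\cup Y$ is a mincut.
\item[(b)] If no terminal lies in both, then $X\setminus Y$ is a mincut.
Hence mincuts with pairwise disjoint terminal sets remain mincuts when all
vertices lying in more than one of them are removed.
\item[(c)] Contracting $X$ into one terminal preserves $\lambda$. A set that
contains or avoids $X\cap T$ is tight after the contraction if and only if
it was tight before.
\end{enumerate}
\end{lemma}
\begin{proof}
Parts (a) and (b) follow from submodularity and posimodularity. For (c),
contraction creates no new cuts. If a mincut $Y$ contains $X\cap T$, then
$X\cup Y$ is a mincut with the same terminals, and it survives the
contraction. The other case follows by taking complements.
\end{proof}

\mypara{Equivalent digraph:} Flows in $H$ are flows in Lawler's digraph
$\vec H$ \cite{Lawler}. For every edge $e$ it has an arc $(e^-,e^+)$ of
capacity $c(e)$, and infinite arcs $(v,e^-)$ and $(e^+,v)$ for $v\in e$. A
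node set is \emph{closed} for a flow if no residual arc leaves it. Given a
maximum $s$-$t$ flow, the minimum $s$-$t$ cuts of $H$ are the sets $W\cap V$
with $W$ closed, $s\in W$ and $t\notin W$ \cite{PQ}. In particular there is
a largest one, and it can be read off in linear time.

\mypara{Hypercactus:} A \emph{hypercactus} is a connected hypergraph in
which every block is a single edge or a cycle of edges of size two. A
\emph{Steiner hypercactus} for $(H,T)$ is a capacitated hypercactus $H^*$ of
size $O(|T|)$ with a map $\phi:T\to V(H^*)$, such that the tight sets are
exactly the preimages of the global mincuts of $H^*$.

Two subsets of $T$ \emph{cross} if they divide $T$ into four nonempty parts.
A cross-free family of bipartitions of $T$, with the bipartitions
$\{\{t\},T-t\}$ added, corresponds to the edges of a unique tree that has
leaf set $T$ and no node of degree two. The \emph{branches} at a node are
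the terminal sets of the subtrees left by removing it. The tight sets are
the nontrivial minimizers of the symmetric submodular function
$A\mapsto\min\{f(X):X\cap T=A\}$, so the following known theorem applies.

\begin{theorem}[\cite{CE,Cunningham}; see also \cite{FJ}]\label{thm:structure}
Let $\Theta$ be the tree of the tight sets that cross no tight set. Every
other tight set is a union of branches at one node of $\Theta$. A node at
which this happens has degree at least four and is of one of two kinds. At a
\emph{brittle} node, all nonempty proper unions of branches are tight. At a
\emph{semi-brittle} node, the branches have a cyclic order whose nonempty
proper intervals are exactly the tight unions.
\end{theorem}

From $\Theta$, the kinds and cyclic orders of its nodes, and the list of
tight singletons, one obtains $H^*$ in linear time, as in \cite{Cheng,CX}.
Give the tree edges capacity $\lambda$, and contract the edge of each leaf
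that is not tight. Split each brittle or semi-brittle node into one vertex
per branch. Join these vertices by one edge of capacity $\lambda$ in the
first case, and by a cycle with capacities $\lambda/2$ in the second.

\section{Isolating terminals without sampling}\label{sec:family}
We need a property of mincuts that survives the deletion of edges. It is a
variant of the extreme sets of Watanabe and Nakamura \cite{WN}. In this
section $H$ may be disconnected and $T$ may be any nonempty vertex set.

\begin{definition}
A set $S$ is \emph{cohesive} for $T$ if it is connected, it meets $T$, and
$f(X)\ge f(S)$ for every $X\subseteq S$ that meets $T$.
\end{definition}

Every connected mincut is cohesive. Our goal is the following theorem.

\begin{theorem}\label{thm:family}
A flow-efficient algorithm computes a family $\cU$ of $\ell^{O(1)}$ subsets
of $T$ such that every cohesive set $S$ has $|S\cap U|=1$ for some
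$U\in\cU$.
\end{theorem}

\begin{lemma}\label{lem:cohesive}
Let $S$ be cohesive for $T$.
\begin{enumerate}
\item[(a)] $S$ stays cohesive if we delete edges not contained in $S$, or
replace $T$ by a subset that meets $S$.
\item[(b)] If $S\cap Y$ and $S\setminus Y$ both meet $T$, then
$f(S)\le 2f(Y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $X\subseteq S$ and $e\not\subseteq S$, then $e\in\delta(X)$ implies
$e\in\delta(S)$. So deleting $e$ lowers $f(S)$ at least as much as $f(X)$,
and it leaves $H[S]$ unchanged. Shrinking $T$ only removes conditions. This
proves (a).

An edge cut by both $S\cap Y$ and $S\setminus Y$ lies in $\delta(Y)$, and an
edge cut by exactly one of them lies in $\delta(S)$. Hence
$2f(S)\le f(S\cap Y)+f(S\setminus Y)\le f(S)+2f(Y)$, which is (b).
\end{proof}

\subsection{Routing flow or separating the terminals}
The next lemma applies the flow step of the cut-matching game \cite{KRV}
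recursively, with arbitrary bisections. The parameter $\mu$ will be a power
of two in $[2^{-\ell},2^\ell]$, so capacities can be scaled to integers.

\begin{lemma}\label{lem:match}
Given a nonempty $A\subseteq V$ and $\mu$, a flow-efficient algorithm finds
$R,A'\subseteq A$ and disjoint sets $X_t$, $t\in A'$, with
$X_t\cap A=\{t\}$, such that
\begin{enumerate}
\item[(a)] $|A\setminus A'|\le 9|R|$;
\item[(b)] the edge set $F=\bigcup_{t\in A'}\delta(X_t)$ has
$c(F)\le\ell\mu|A|$;
\item[(c)] $f(S)\ge\mu|S\cap A|/4$ for every $S$ with $S\cap A\subseteq R$.
\end{enumerate}
\end{lemma}
\begin{proof}
We process vertex sets $X$ recursively, starting with $V$. Let
$a=|X\cap A|$. If $X\cap A=\{t\}$, add $t$ to $A'$ and put $X_t=X$.
Otherwise divide $X\cap A$ into $P$ and $Q$ with
$|P|=\lfloor a/2\rfloor\ge a/3$. Compute a maximum flow in $H[X]$ in which
each vertex of $P$ supplies at most $\mu$ and each vertex of $Q$ absorbs at
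most $\mu$.

If the value is at least $\mu|P|/2$, then at least $|P|/3\ge a/9$ vertices
of $P$ supply at least $\mu/4$. Add them to $R$ and stop processing $X$.
Otherwise a minimum cut gives $Y\subseteq X$ with
\[
\mu|P\setminus Y|+\mu|Q\cap Y|+f_{H[X]}(Y)<\mu|P|/2\le\mu a/4 .
\]
Both $Y$ and $X\setminus Y$ then contain more than $|P|/2\ge a/6$ vertices
of $A$, and we recurse on both.

Part (a) is immediate. Sets are divided on at most $4\ell$ levels of the
recursion. The sets on one level are disjoint, and the edges cut on it have
capacity at most $\mu|A|/4$. This gives (b) and the running time. For (c),
the flows that contributed to $R$ use disjoint sets of edges and end in
$A\setminus R$, hence outside $S$.
\end{proof}

\subsection{Deleting edges shared by many terminals}
In a graph, part (b) would bound $\sum_t f(X_t)$, since an edge leaves at
most two of the $X_t$. In a hypergraph we get a comparable bound after
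deleting some edges. Let $L=3\ell$.

\begin{lemma}\label{lem:delete}
In the setting of Lemma~\ref{lem:match}, one maximum flow of size $O(p)$
yields $D\subseteq F$, sets $Y_t$ with $t\in Y_t\subseteq X_t$, and numbers
$g_t(e)\in[0,c(e)]$ for $t\in A'$ and $e\in D$, at most $p$ of them nonzero,
with the following properties. Let $f'$ be the cut function of $H-D$.
\begin{enumerate}
\item[(a)] $\sum_t g_t(e)=Lc(e)$ for every $e\in D$.
\item[(b)] $\sum_t f'(Y_t)\le Lc(F)$.
\item[(c)] Suppose that $B\subseteq A'$ has $\sum_{b\in B}g_b(e)>c(e)$ for
every $e\in D$. If $S$ is cohesive for $A$ in $H$ and $S\cap B=\emptyset$,
then no edge of $D$ is contained in $S$.
\end{enumerate}
\end{lemma}
\begin{proof}
The network has one part for each $t\in A'$. It consists of the equivalent
digraph of $H[X_t]$ and, for each $e\in\delta(X_t)$, a node $e_t$ with
infinite arcs from the vertices of $e\cap X_t$. For each $e\in F$ add a node
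$z_e$, arcs $(e_t,z_e)$ of capacity $c(e)$, and an arc of capacity $Lc(e)$
from $z_e$ to the sink. Join the source to every $t$ by an infinite arc.
Thus every edge that meets $X_t$ has exactly one finite arc with its tail in
part $t$.

Take a maximum flow and the source side $W$ of a minimum cut. Put
$Y_t=W\cap X_t$ and $D=\{e:z_e\in W\}$. Let $g_t(e)$ be the flow on
$(e_t,z_e)$, or zero if there is no such arc, and let $\varphi_t$ be the
flow from the source to $t$. Arcs leaving $W$ are saturated, which gives
(a). We claim that whenever $t\in Z\subseteq X_t$,
\begin{equation}\label{eq:sandwich}
f'(Y_t)+g_t(D)\ \le\ \varphi_t\ \le\ f'(Z)+g_t(D\cap\delta(Z)).
\end{equation}
No flow enters $W$, so the nodes of $W$ in part $t$ receive exactly
$\varphi_t$ from outside. They send out $g_t(e)$ for each $e\in D$. They
also send out $c(e)$ for each $e\in\delta(Y_t)\setminus D$, because the
finite arc of such an edge leaves $W$. This is the left inequality. The
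right one holds because every path from $t$ to the sink uses the finite arc
of an edge of $\delta(Z)$. Since $\sum_t\varphi_t\le Lc(F)$, part (b)
follows.

For (c), let $D_S$ be the set of edges of $D$ contained in $S$. For
$b\in B$, apply \eqref{eq:sandwich} with $Z=Y_b\setminus S$. No edge of
$D_S$ meets $Z$, so
\[
f'(Y_b)-f'(Y_b\setminus S)\le -g_b(D_S).
\]
Remove the disjoint sets $Y_b$ from $S$ one at a time, and call the result
$S'$. By posimodularity, removing $Y_b$ lowers $f'$ by at least $g_b(D_S)$.
An edge of $D\cap\delta(S')$ lies in $\delta(S)$ or in $D_S$. Therefore
\[
f(S')\le f(S)+c(D_S)-\sum_{b\in B}g_b(D_S).
\]
If $D_S\neq\emptyset$, this is less than $f(S)$. But
$S'\cap A=S\cap A\ne\emptyset$, so $S$ would not be cohesive.
\end{proof}

The set $D$ does not depend on $B$, so we can choose one $B$ after all
deletions have been made. We use the method of pessimistic estimators
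\cite{Raghavan}.

\begin{lemma}\label{lem:color}
Suppose that numbers $a_{e,t}\in[0,1]$, with $\tO(p)$ of them nonzero,
satisfy $\sum_{t\in T}a_{e,t}=L$ for each of at most $m$ indices $e$. In
$\tO(p)$ deterministic time we can divide $T$ into two classes so that, for
every $e$, the sum of $a_{e,t}$ over each class exceeds $1$.
\end{lemma}
\begin{proof}
Choose signs $\chi_t=\pm1$ one at a time, and consider
\[
\Psi=\sum_e\sum_{\sigma=\pm1}\ \prod_{t\text{ chosen}}
\bigl(1-\sigma\chi_t a_{e,t}/2\bigr).
\]
Initially $\Psi\le 2m\le 2^\ell$. The two choices for the next sign leave
$\Psi$ unchanged on average, and we take the better one. Storing the
products as floating point numbers with $O(\ell)$ bits, we lose a factor of
at most $1+1/(2n)$ per choice, so $\Psi\le 2^{\ell+1}$ at the end. If class
$\sigma$ had sum at most $1$ for some $e$, the corresponding product would
be at least $\frac12(3/2)^{L-1}>2^{\ell+1}$.
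\end{proof}

\subsection{Constructing the family}
Let $K=240\ell^3$, and note that $K<2^{\ell-1}$.

\begin{lemma}\label{lem:reduce}
A flow-efficient algorithm finds $R^*\subseteq T$ with
$|R^*|\ge|T|/(80\ell)$ such that every cohesive $S$ with
$S\cap T\subseteq R^*$ has $|S\cap T|\le 8K$.
\end{lemma}
\begin{proof}
Start with $A=T$ and $\mu=2^\ell$, and repeat the following steps on a copy
of $H$.
\begin{enumerate}
\item If $K\mu<1$, set $R=A$ and stop.
\item Apply Lemma~\ref{lem:match}. If $|R|\ge|T|/(40\ell)$, stop.
\item Apply Lemma~\ref{lem:delete} and delete $D$. Replace $A$ by
$\{t\in A':f'(Y_t)\le K\mu/2\}$, and then halve $\mu$.
\end{enumerate}
At the start of each iteration, every $t\in A$ has a set $Y$ with
$Y\cap A=\{t\}$ whose current cut value is at most $K\mu$. Initially we may
take $Y=\{t\}$, and afterwards $Y=Y_t$.

Step 3 runs at most $2\ell$ times. Each time, the number of terminals that
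leave $A$ is at most
\[
\frac{9|T|}{40\ell}+\frac{L\ell\mu|T|}{K\mu/2}=\frac{|T|}{4\ell}.
\]
So $|A|\ge|T|/2$ throughout, and $|R|\ge|T|/(40\ell)$ at either stop.

For each deleted edge put $a_{e,t}=g_t(e)/c(e)$, using the iteration that
deleted it, with $a_{e,t}=0$ for $t$ outside that iteration's $A'$. Apply
Lemma~\ref{lem:color}, let $B$ be a class containing at most half of $R$,
and output $R^*=R\setminus B$.

Let $S$ be cohesive with $S\cap T\subseteq R^*$. Then $S$ avoids $B$, and
$S\cap A=S\cap T$ in every iteration. By induction, using
Lemma~\ref{lem:delete}(c) with $B\cap A'$ and Lemma~\ref{lem:cohesive}(a),
$S$ is cohesive in the final hypergraph. Let $f$ now denote the cut function
of that hypergraph, and suppose $|S\cap T|\ge2$. The invariant gives a set
$Y$ that splits $S\cap T$ and has $f(Y)\le K\mu$. As $S$ is connected,
$f(Y)\ge1$, so we stopped in Step 2. Lemmas~\ref{lem:match}(c)
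and~\ref{lem:cohesive}(b) now give $\mu|S\cap T|/4\le f(S)\le 2K\mu$.
\end{proof}

We finish as Li and Panigrahi \cite{LP} do, by thinning the terminals
repeatedly and hashing at every stage.

\begin{proof}[Proof of Theorem~\ref{thm:family}]
Let $T_1=T$. Obtain $R_i$ by applying Lemma~\ref{lem:reduce} to $(H,T_i)$,
and put $T_{i+1}=T_i\setminus R_i$. No terminals remain after $O(\ell^2)$
steps. Number the vertices $1,\dots,n$. Let $\cU$ consist of the
intersections of each $R_i$ with each residue class modulo each of the first
$8K\ell$ primes.

Given a cohesive $S$, take the last $i$ for which $S$ meets $T_i$. Then $S$
is cohesive for $T_i$ and $S\cap T_i\subseteq R_i$, so
$1\le|S\cap R_i|\le8K$. Fix $s\in S\cap R_i$. Fewer than $8K\ell$ primes
divide a difference $s-s'$ with $s'\in(S\cap R_i)-s$. For any other prime,
the residue class of $s$ meets $S\cap R_i$ only in $s$.
\end{proof}

\section{Deterministic Mincut and Hypercactus Representation}
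\begin{theorem}\label{thm:main}
A flow-efficient algorithm computes $\lambda$, a mincut and a Steiner
hypercactus for $(H,T)$. In particular, they can be computed
deterministically in $p^{1+o(1)}\log^{O(1)}(2C)$ time.
\end{theorem}

The second sentence follows from the first, because a maximum flow with $k$
arcs and integer capacities at most $C'$ can be found deterministically in
$k^{1+o(1)}\log(2C')$ time \cite{flow}. Like Chekuri and Xu \cite{CX}, we
first find a prime decomposition, in the form of a maximal laminar family of
tight sets, and then glue its pieces. We reach logarithmic recursion depth
with the maximal isolating cuts of He, Huang and Saranurak \cite{HHS}.

\subsection{Covering the connected mincuts}
Fix $U\subseteq V$ with $|U|\ge2$. For $\emptyset\ne A\subsetneq U$, an
\emph{$A$-cut} is a set $X$ with $X\cap U=A$. Take the largest minimum
$A$-cut, discard its components that avoid $A$, and call the result $M(A)$.
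This is a minimum $A$-cut. It contains every minimum $A$-cut all of whose
components meet $A$. The next lemma and its proof follow \cite{HHS}; we
include the argument in the form we need.

\begin{lemma}\label{lem:isolate}
Every vertex lies in at most two of the sets $M(\{u\})$, $u\in U$, and a
flow-efficient algorithm computes all of them.
\end{lemma}
\begin{proof}
Let $A_1,A_2,A_3$ be disjoint, and put $M_i=M(A_i)$. We show that
$I=M_1\cap M_2\cap M_3$ is empty. Let $M_i'$ be the part of $M_i$ outside
the other two sets. It is an $A_i$-cut, so $\sum_i f(M_i')\ge\sum_i f(M_i)$.

Every edge contributes at least as much to the right side as to the left.
Indeed, if it meets two or more of the $M_i'$, it is cut by each of the
corresponding $M_i$. If it meets only one and is cut by it, it is cut by
some $M_j$. Now suppose $I\ne\emptyset$. Since $I$ avoids $A_1$ and every
component of $M_1$ meets $A_1$, some edge $e\subseteq M_1$ lies in
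$\delta(I)$. This edge avoids $M_2'$ and $M_3'$. It is cut by $M_2$ or
$M_3$, and by both if it meets $M_1'$. So it contributes strictly more to
the right side, a contradiction.

If $A'\subseteq A$, submodularity shows that $M(A')\cup M(A)$ is a minimum
$A$-cut, and hence $M(A')\subseteq M(A)$. Bisect $U$ recursively. Below the
first level, compute $M(A')$ for each half $A'$ of $A$ by a maximum flow in
which $V\setminus M(A)$ is merged into the sink. This instance has size
$O(\vol(M(A)))$. The sets $A$ on one level are disjoint, so by the claim
above their instances have total size $O(p)$.
\end{proof}

\begin{lemma}\label{lem:cover}
A flow-efficient algorithm computes $\lambda$ and a mincut. Given a nonempty
$Q\subseteq T$, it also computes a list $\cM(Q)$ of connected mincuts
avoiding $Q$, each with a terminal called its \emph{center}, such that
\begin{enumerate}
\item[(a)] every vertex lies in $\ell^{O(1)}$ members of the list;
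\item[(b)] every connected mincut $S$ avoiding $Q$ is contained in a member
whose center lies in $S$.
\end{enumerate}
\end{lemma}
\begin{proof}
For every $U\in\cU$ with $U\not\subseteq Q$, apply Lemma~\ref{lem:isolate}
to $U\cup Q$. Record the sets $M(\{u\})$ for $u\in U\setminus Q$, with
center $u$. They are connected and have value at least $\lambda$. If $S$ is
as in (b), then $S\cap U=\{u\}$ for some $U$ and $u$. In that case $S$ is a
minimum $\{u\}$-cut, so $M(\{u\})$ is a mincut containing $S$.

When $Q$ is a single terminal, such an $S$ exists: take a mincut avoiding
$Q$, and a component of it that meets $T$. The smallest recorded value is
then $\lambda$. Once $\lambda$ is known, let $\cM(Q)$ be the recorded sets
of value $\lambda$.
\end{proof}

\subsection{Computing a prime decomposition}
Fix a root $r\in T$, and let $\tau=|T|-1$.

\begin{lemma}\label{lem:laminar}
A flow-efficient algorithm computes a maximal laminar family $\cL$ of tight
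subsets of $T-r$.
\end{lemma}
\begin{proof}
The algorithm has four steps.

\emph{Step 1.} Let $Q$ consist of $r$ and the centers of the members of
$\cM(\{r\})$ that have more than $\tau/2$ terminals. By
Lemma~\ref{lem:cover}, $|Q|\le\ell^{O(1)}$, and every connected mincut
avoiding $Q$ has at most $\tau/2$ terminals.

\emph{Step 2.} Merge members of $\cM(Q)$ that share a terminal, until no two
do. By Lemma~\ref{lem:uncross}(a), the resulting sets $X_1,\dots,X_d$ are
connected mincuts avoiding $Q$. The sets $A_i=X_i\cap T$ are disjoint and
have size at most $\tau/2$. Lemma~\ref{lem:uncross}(b) gives disjoint
mincuts $X_i'$ with $X_i'\cap T=A_i$. For each $i$, contract
$V\setminus X_i'$ into a new root and recurse. By
Lemma~\ref{lem:uncross}(c), this returns a maximal laminar family of tight
subsets of $A_i$, which includes $A_i$. Let $\cL$ be the union of these
families.

\emph{Step 3.} Group the $X_i$ according to the edge set $\delta(X_i)$, by
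sorting. Any nonempty union within a group is a mincut. Order each group
arbitrarily, and add to $\cL$ the union of the $A_i$ over each nonempty
prefix of the order.

\emph{Step 4.} Do the following for each $u\in Q-r$ in turn. Contract each
set that is maximal among the members of $\cL$ avoiding $u$, and compute a
maximum $u$-$r$ flow. If its value exceeds $\lambda$, go to the next $u$.
Otherwise consider the closed sets containing $u$ and not $r$. Their
terminal sets are exactly the tight subsets of $T-r$ that contain $u$ and
split no contracted set. The members of $\cL$ containing $u$ are a chain of
such sets, so their closures are nested and have no additional terminals.
Extend these closures to a maximal chain of closed sets containing $u$ and
not $r$, and add the terminal sets of this chain to $\cL$. Consecutive
closed sets in the chain differ by one strong component of the residual
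digraph, and a topological sort finds the chain in linear time.

\smallskip
The family $\cL$, which we store as a forest, stays laminar. To prove that
it is maximal, let $A\subseteq T-r$ be a tight set that crosses no member of
$\cL$. We show that $A\in\cL$.

Suppose that $A$ contains some $u\in Q$. Then $A$ splits none of the sets
contracted for $u$, so it is the terminal set of a closed set. It is
comparable with all terminal sets of the chain, and it splits no strong
component. So it is one of them.

If $A\subseteq A_i$ for some $i$, then $A\in\cL$ by the recursion.

In the remaining case $A$ avoids $Q$ and lies in no $A_i$. Take a mincut $S$
with $S\cap T=A$ all of whose components meet $T$, and let $F=\delta(S)$.
Each component $S_1$ has $\delta(S_1)\subseteq F$ and $f(S_1)\ge\lambda$.
Hence $\delta(S_1)=F$, and $S_1$ is contained in some $X_i$. We claim that
$S_1=X_i$.

Let $F_0$ be the set of edges of $F$ contained in $X_i$. Every edge of $F$
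meets $S_1$, so $\delta(X_i)\cap F=F\setminus F_0$. The other edges of
$\delta(X_i)$ therefore have total capacity $c(F_0)$, and each lies inside
$S$ or inside $V\setminus S$. The disjoint sets $S\setminus X_i$ and
$V\setminus(S\cup X_i)$ both contain terminals, and they cut only edges of
$\delta(X_i)$. Thus
\[
2\lambda\le f(S\setminus X_i)+f\bigl(V\setminus(S\cup X_i)\bigr)
\le 2\bigl(\lambda-c(F_0)\bigr)+c(F_0).
\]
So $F_0=\emptyset$. As $X_i$ is connected and contains no edge of
$\delta(S_1)$, the claim follows. Hence $A$ is the union of at least two
sets $A_i$ from one group. It crosses no prefix union of that group, so it
is one.

Each recursive call at least halves $\tau$. The calls at one depth have
disjoint sets of non-root vertices, so their total size is $O(p)$.
\end{proof}

\subsection{Hypercactus representation}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:cover} and~\ref{lem:laminar}, we have $\lambda$, a mincut
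and $\cL$. The family $\cL$ contains all tight singletons in $T-r$, and it
contains $T-r$ if $\{r\}$ is tight. It remains to recover the tree $\Theta$
of Theorem~\ref{thm:structure}, with its kinds of nodes and cyclic orders.

Let $\Theta'$ be the tree of $\cL$. By maximality, $\Theta'$ arises from
$\Theta$ by expanding each brittle or semi-brittle node into a subtree whose
nodes have degree three in $\Theta'$. Consider an edge of $\Theta'$ whose
ends both have degree three. Let $A_1,A_2$ be the other branches at one end,
and $A_3,A_4$ those at the other end, with $r\in A_4$. We test whether
$A_1\cup A_3$ and $A_2\cup A_3$ are tight.

If the edge belongs to $\Theta$, neither is tight, since both cross
$A_1\cup A_2$. Inside a brittle node both are tight. Inside a semi-brittle
node exactly one is, and it determines the cyclic order of the four
branches. These answers therefore give $\Theta$ and, by propagating an
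orientation through each subtree, its cyclic orders in linear time.

Each test is one maximum flow, and we must keep the total size small. Root
$\Theta'$ at $r$, and identify every other node with the set of terminals
below it. Assign the two tests above to the node $A_1\cup A_2\cup A_3$. A
node receives at most four tests, each about a union of its children and
grandchildren. There are no tests if $\tau\le2$.

Otherwise the nodes with more than $\tau/2$ terminals form a path
$P_1\subset\dots\subset P_k=T-r$, and $P_1,\dots,P_{k-1}$ are tight. Compute
a maximum flow from a terminal of $P_1$ to $r$. Taking closures gives
mincuts $W_1\subset\dots\subset W_{k-1}$ with $W_j\cap T=P_j$. For
$3\le j<k$, the sets tested at $P_j$ lie in $P_j$ and do not split
$P_{j-2}$. By Lemma~\ref{lem:uncross}(c), we can test them after contracting
$W_{j-2}$ and $V\setminus W_j$. The remaining edges that avoid
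$W_j\setminus W_{j-2}$ join the two contracted vertices. We replace them by
one edge, whose capacity is determined by $f(W_j)=\lambda$. This instance
has size $O(\vol(W_j\setminus W_{j-2}))$, and these sizes sum to $O(p)$. The
tests at $P_1$, $P_2$ and $P_k$ are run on the whole hypergraph.

Every other test belongs to a node contained in a maximal member of $\cL$
of size at most $\tau/2$. These members are disjoint. Contract each into one
terminal, apply Lemma~\ref{lem:isolate} to the resulting terminal set, and
use Lemma~\ref{lem:uncross}(b). This gives disjoint mincuts for them. We
recurse on each mincut with its complement contracted. As before, there are
$O(\ell)$ levels of total size $O(p)$ each.
\end{proof}

\section{Near-linear time mincut in uncapacitated hypergraphs}\label{sec:near}
In this section $H$ is uncapacitated and $T=V$. An event holds \emph{with
high probability} if it fails with probability at most $2^{-b\ell}$, where
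the constant $b$ can be made as large as we like.

\begin{theorem}\label{thm:near}
A global mincut of an uncapacitated hypergraph can be found with high
probability in $p\log^{O(1)}p$ time.
\end{theorem}

We build on two ideas for graphs. Karger and Levine \cite{KL} find
augmenting paths in a random sample of the residual graph. Forster et al.\
\cite{FNSYY} keep a cut search local by sending flow to random sinks. The
analysis in \cite{KL} counts near-minimum cuts, of which a hypergraph can
have exponentially many. We use a different sampling scheme and a different
analysis.

\subsection{Sampling segments of a flow}
A \emph{path} is a sequence $v_0,e_1,v_1,\dots,e_j,v_j$ of distinct vertices
and edges with $v_{i-1},v_i\in e_i$. Fix $\varphi$ edge-disjoint paths that
start at a vertex $t$ and end anywhere. They form an integral flow in
$\vec H$. Their edges are \emph{used}, and the other edges are \emph{free}.

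For $E'\subseteq E$, reachability \emph{in $E'$} refers to the residual
digraph restricted to $V$ and the nodes $e^\pm$ with $e\in E'$. We need
three facts, each read off from the residual arcs.
\begin{enumerate}
\item[(R1)] The vertices of a free edge of $E'$ reach one another.
\item[(R2)] If $e_i,e_{i+1}\in E'$ are consecutive on a path, every vertex
of $e_{i+1}$ reaches every vertex of $e_i$, through $e_{i+1}^-,v_i,e_i^+$.
\item[(R3)] Call $e\in\delta(X)$ \emph{open} for $X$ unless it carries a
unit from a vertex of $X$ to a vertex outside $X$. If $E'$ contains an open
edge, some vertex of $X$ reaches a vertex outside $X$.
\end{enumerate}

Number the edges of each path $0,1,2,\dots$, starting from its \emph{last}
edge. Suppose that $0\le h\le\ell$ and that $e$ has a number $i$ divisible
by $2^h$. The edges of that path with numbers in $[i,i+2^{h+1})$ form a
\emph{segment} with \emph{name} $(e,h)$. Each free edge $e$ is a segment by
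itself, with name $(e,0)$. An edge lies in at most $\kappa=2(\ell+1)$
segments.

\begin{lemma}\label{lem:sample}
There is $\beta=O(\ell^2)$ with the following property. Suppose that
$\lambda-\varphi\ge\beta N$ for an integer $N\ge1$. Choose each segment
independently with probability $1/N$, and let $E'$ be their union. With high
probability, $t$ reaches every vertex in $E'$.
\end{lemma}
\begin{proof}
Let $\Delta=\lambda-\varphi$. It suffices to analyze the union of $\ell+3$
independent rounds, each choosing segments with probability
$1/(N(\ell+3))$.

A \emph{piece} is a free edge or a subpath of a path. A subpath whose number
of edges lies in $(2^{h-1},2^h]$ is contained in a segment of level $h$, and
such a segment contains at most four edge-disjoint subpaths of those
lengths. So, given at least $\Delta/6$ edge-disjoint pieces fixed before a
round, the round covers one of them entirely, except with probability
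$\exp(-\beta/(24(\ell+3)))$. We use this fact $O(n^2\ell)$ times, and choose
$\beta$ so that all uses succeed with high probability.

For $\emptyset\ne X\subsetneq V$, let $j_0(X)$ be the number of free edges
in $\delta(X)$, and let $j_P(X)$ be the number of edges of the path $P$ in
$\delta(X)$. Call $X$ \emph{thin} if
\[
j_0(X)+\sum_P\lfloor j_P(X)/3\rfloor<\Delta/6 .
\]
Since $f(X)\ge\lambda$ and $j\le\min\{j,2\}+3\lfloor j/3\rfloor$, a thin set
satisfies
\begin{equation}\label{eq:thin}
\sum_P\min\{j_P(X),2\}>\lambda-\Delta/2=\varphi+\Delta/2 .
\end{equation}

A \emph{cluster} is a maximal set of vertices that reach one another in the
edges chosen so far. It is \emph{settled} if it equals $V$ or contains a
thin set. An unsettled cluster $X$ is not thin. So there are at least
$\Delta/6$ edge-disjoint pieces, each a free edge of $\delta(X)$ or a
subpath with three edges of $\delta(X)$. Any one of them merges $X$ with
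another cluster. For a free edge this is (R1). For a subpath, take a vertex
$w\notin X$ in the middle one of the three edges; by (R2), $X$ reaches $w$
and $w$ reaches $X$. Each round therefore at least halves the number of
unsettled clusters, and after $\ell+1$ rounds all clusters are settled.

If only one cluster remains, we are done. Otherwise pick a thin set in each.
For two of these sets $X,X'$, inequality \eqref{eq:thin} gives
\[
\sum_P\bigl(\min\{j_P(X),2\}+\min\{j_P(X'),2\}\bigr)>2\varphi+\Delta .
\]
There are $\varphi$ terms, each at most $4$, so more than $\Delta/2$ of them
are at least $3$. Each corresponding path has two distinct edges, one
meeting $X$ and one meeting $X'$. The next round covers such a path, and by
(R2) one of the two clusters then reaches the other. This holds for all
pairs, so the clusters are now totally ordered by reachability. In
particular, at most $n$ nonempty vertex sets are closed under reachability.

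Let $X$ be one of these sets, with $t\in X\ne V$, and suppose it has $o$
open edges. The net flow out of $X$ is at least $f(X)-2o$ and at most
$\varphi$, so $o\ge\Delta/2$. The last round therefore chooses an open edge
for every such $X$. The set that $t$ finally reaches was already closed
before that round, so by (R3) it is $V$.
\end{proof}

\subsection{A local algorithm}
Fix a vertex $r$ and, for the analysis, a mincut $S$ avoiding $r$. Suppose
we know $\nu$ with $\nu/2<\vol(S)\le\nu$. Let $d$ be the minimum degree, and
let $N_0$ be the largest power of two not exceeding $d$.

Call an edge \emph{big} if it has more than $\nu/d$ vertices, and
\emph{small} otherwise. No big edge is contained in $S$, since
$|S|\le\nu/d$. We add $r$ to every big edge. This lowers no cut and
preserves $f(S)$, so it preserves $\lambda$.

Let $\Phi=(2\beta\kappa+1)(\ell+1)$. For each of $\Phi$ phases, give every
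possible name $(e,h)$ an independent uniform label in
$\{0,\dots,N_0-1\}$. For each phase and each vertex $v$, store the names
with $v\in e$, sorted by label. This preprocessing takes $\tO(p)$ time, and
all runs of the following procedure share it.

The procedure $\textsc{Local}(t)$ starts with the empty flow and $N=N_0$.
Each phase consists of these steps.
\begin{enumerate}
\item Mark $r$. Mark every other vertex $v$ independently with probability
$\min\{1,\deg(v)/(10\Phi\nu)\}$. The marks are new in each phase and are
drawn when first needed. If $t$ is marked, abandon the run.
\item Divide the labels into $N$ equal ranges. This divides the names, and
hence the segments, into $N$ \emph{classes}. For each class, search from $t$
in the union of its segments until a marked vertex is found. On arriving at
a node $e^+$, the search visits all vertices of $e$ at once, beginning with
$r$ if $r\in e$.
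\item If all $N$ searches succeed, augment the flow by at least $N/\kappa$,
as explained below. If one fails and $N>1$, halve $N$. If one fails and
$N=1$, output the set $X$ of vertices it reached and the flow value
$\varphi$.
\end{enumerate}

To augment, send $1/\kappa$ along each of the $N$ simple residual paths
found. This is feasible, because an edge belongs to at most $\kappa$
classes. A fractional flow on $k$ arcs can be rounded in $O(k\log k)$ time
to an integral flow of at least the same value, with each arc rounded up or
down \cite{KP}. Do this on the support of the new flow, with its endpoints
joined to a common sink. Add the result to the old flow, decompose the sum
into paths, and discard cycles.

When $N=1$, the single class contains every edge. So an output set $X$ has
no open edge, and $f(X)\le\varphi$. It also contains $t$ and avoids $r$.

\begin{lemma}\label{lem:local}
If $t\in S$, then with probability at least $4/5$, $\textsc{Local}(t)$
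outputs a mincut with $\varphi=\lambda$ within $\Phi$ phases and $\tO(\nu)$
time.
\end{lemma}
\begin{proof}
With probability at least $9/10$, no vertex of $S$ is marked in the first
$\Phi$ phases. Then all paths end outside $S$, so $\varphi\le\lambda$, and
any output is a mincut with $\varphi=\lambda$. The other events below hold
with high probability, and we take a union bound.

The labels of a phase are independent of the flow at its start. By
Lemma~\ref{lem:sample}, a search therefore fails only if
$\lambda-\varphi<\beta N$. Initially $\lambda\le d<2N_0$, so
$\lambda-\varphi<2\beta N$ holds throughout. Each value of $N$ thus lasts at
most $2\beta\kappa+1$ phases, and there are at most $\Phi$ phases.

Until a search stops, its course is independent of the current marks. Hence
the unmarked vertices it visits have volume $O(\Phi\nu\ell)$. By the
Chernoff bound and $\deg(v)\ge N$, every vertex $v\ne r$ stores
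$O(\ell\deg(v)/N)$ names in each class. So a search visits $\tO(\nu/N)$
unmarked vertices, and together they store $\tO(\nu/N)$ names of its class.

It follows that the small free edges scanned by a search have total size
$\tO(\nu/N)$. Indeed, each of them except possibly the last has its name
stored at all its vertices, which are visited and unmarked. The last has
size at most $\nu/d\le\nu/N$. A small free edge can become used only after
being scanned. Summing over classes and phases, the small used edges always
have total size $\tO(\nu)$.

No search leaves $r$, and a search arriving at $e^+$ for a big edge $e$ ends
at $r$ immediately. So a used big edge is the last edge of its path, and
every segment containing it is named after it. There are at most
$\lambda\le\nu$ such edges. In particular, a search finds the free edges and
the big edges of its class at a vertex from the sorted list of names. For
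the small used edges we build lists by vertex and class at the start of the
phase. Building these lists, and scanning each such edge in at most $\kappa$
classes, takes $\tO(\nu)$ time.

The searches of a phase therefore take $\tO(\nu)$ time in total. The flows
involved have support $\tO(\nu)$, so rounding and decomposing them takes
$\tO(\nu)$ time as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:near}]
For each power of two $\nu$ between $d$ and $2p$, do the preprocessing. Run
$\textsc{Local}$ from $\lceil4p/\nu\rceil$ vertices, drawn independently in
proportion to their original degrees. Abandon a run that exceeds the bounds
of Lemma~\ref{lem:local}. This takes $\tO(p)$ time in total.

For the correct $\nu$, some starting vertex lies in $S$ with probability at
least $1-e^{-2}$. Repeat everything $O(\ell)$ times, and return an output
with the smallest $\varphi$. Every output is a cut of the original
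hypergraph of value at most its $\varphi$, and with high probability some
output has $\varphi=\lambda$.
\end{proof}

Both theorems combine with the sparsifier of Chekuri and Xu to improve their
$O(p+\lambda n^2)$ bound.

\begin{corollary}
For an uncapacitated hypergraph, a hypercactus of the global mincuts can be
computed deterministically in $O(p)+(\lambda n)^{1+o(1)}$ time. A global
mincut can be found with high probability in $O(p)+\tO(\lambda n)$ time.
\end{corollary}
\begin{proof}
After $O(p)$ preprocessing, for any $k$ one can obtain in $O(kn)$ time an
uncapacitated hypergraph $H_k$ on $V$ of size $O(kn)$ with
$\min\{k,f_H\}\le f_{H_k}\le f_H$ \cite{CX}. Apply Theorem~\ref{thm:main} or
Theorem~\ref{thm:near} to $H_k$ for $k=2,4,8,\dots$, until the mincut value
is less than $k$. Then $k\le2\lambda$, and $H_k$ has the same mincuts as
$H$.
\end{proof}

\section{Concluding Remarks}
The natural common strengthening of our two theorems is a deterministic
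near-linear-time algorithm for the global mincuts of a capacitated
hypergraph. We have not proved this. By Theorem~\ref{thm:main}, for
polynomially bounded capacities it would follow from a deterministic
near-linear-time maximum flow algorithm. The method of
Section~\ref{sec:near} avoids that subroutine, but it finds only one mincut
and relies on unit capacities: each search routes one unit, and every vertex
has at least $\lambda$ incident edges to pay for the searches.

We have not optimized the logarithmic factors. The number of flows in
Section~\ref{sec:family} grows with $\log C$, so our bound does not replace
the strongly polynomial bound of \cite{CX} for arbitrary real capacities. It
would be interesting to remove this dependence.

\begin{thebibliography}{99}\small
\bibitem{GH} A. Abboud, R. Kyng, J. Li, D. Panigrahi, M. Probst Gutenberg,
T. Saranurak, W. Yuan and W. Yuan. Deterministic almost-linear-time
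Gomory--Hu trees. arXiv:2507.20354, 2025.
\bibitem{BCMN} C. Beideman, K. Chandrasekaran, S. Mukhopadhyay and
D. Nanongkai. Faster connectivity in low-rank hypergraphs via expander
decomposition. IPCO 2022.
\bibitem{flow} J. van den Brand, L. Chen, R. Kyng, Y. P. Liu, R. Peng,
M. Probst Gutenberg, S. Sachdeva and A. Sidford. A deterministic
almost-linear time algorithm for minimum-cost flow. FOCS 2023.
arXiv:2309.16629.
\bibitem{CQ} C. Chekuri and K. Quanrud. Isolating cuts, (bi-)submodularity,
and faster algorithms for global connectivity problems. arXiv:2103.12908,
2021.
\bibitem{CX} C. Chekuri and C. Xu. Computing minimum cuts in hypergraphs.
SODA 2017. arXiv:1607.08682.
\bibitem{Cheng} E. Cheng. Edge-augmentation of hypergraphs.
\emph{Math. Program.} 84, 1999.
\bibitem{Cunningham} W. H. Cunningham. Decomposition of submodular
functions. \emph{Combinatorica} 3, 1983.
\bibitem{CE} W. H. Cunningham and J. Edmonds. A combinatorial decomposition
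theory. \emph{Canad. J. Math.} 32, 1980.
\bibitem{DL} M. Ding and J. Li. Deterministic minimum Steiner cut in maximum
flow time. arXiv:2312.16415.
\bibitem{FJ} T. Fleiner and T. Jord\'an. Coverings and structure of crossing
families. \emph{Math. Program.} 84, 1999.
\bibitem{FLSW} H. Fleischmann, J. Li, T. Saranurak and B. Wang. Directed
global minimum cut in almost-linear time. arXiv:2610.10898, 2026.
\bibitem{FNSYY} S. Forster, D. Nanongkai, T. Saranurak, L. Yang and
S. Yingchareonthawornchai. Computing and testing small connectivity in
near-linear time and queries via fast local cut algorithms. SODA 2020.
\bibitem{FPZ} K. Fox, D. Panigrahi and F. Zhang. Minimum cut and minimum
$k$-cut in hypergraphs via branching contractions. SODA 2019.
\bibitem{HHS} Z. He, S.-E. Huang and T. Saranurak. Cactus representations in
polylogarithmic max-flow via maximal isolating mincuts. SODA 2024.
arXiv:2311.10706.
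\bibitem{HHS2} Z. He, S.-E. Huang and T. Saranurak. Cactus representation of
minimum cuts: derandomize and speed up. SODA 2024. arXiv:2401.10856.
\bibitem{HLRW} M. Henzinger, J. Li, S. Rao and D. Wang. Deterministic
near-linear time minimum cut in weighted graphs. SODA 2024.
arXiv:2401.05627.
\bibitem{KP} D. Kang and J. Payor. Flow rounding. arXiv:1507.08139, 2015.
\bibitem{Karger} D. R. Karger. Minimum cuts in near-linear time.
\emph{J. ACM} 47, 2000.
\bibitem{KL} D. R. Karger and M. S. Levine. Fast augmenting paths by random
sampling from residual graphs. \emph{SIAM J. Comput.} 44, 2015.
\bibitem{KRV} R. Khandekar, S. Rao and U. Vazirani. Graph partitioning using
single commodity flows. \emph{J. ACM} 56, 2009.
\bibitem{KW} R. Klimmek and F. Wagner. A simple hypergraph min cut
algorithm. Technical report, Freie Universit\"at Berlin, 1996.
\bibitem{Lawler} E. L. Lawler. Cutsets and partitions of hypergraphs.
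\emph{Networks} 3, 1973.
\bibitem{LP} J. Li and D. Panigrahi. Deterministic min-cut in
poly-logarithmic max-flows. FOCS 2020. arXiv:2111.02008.
\bibitem{MW} W.-K. Mak and D. F. Wong. A fast hypergraph min-cut algorithm
for circuit partitioning. \emph{Integration} 30, 2000.
\bibitem{MN} S. Mukhopadhyay and D. Nanongkai. A note on isolating cut lemma
for submodular function minimization. arXiv:2103.15724, 2021.
\bibitem{PQ} J.-C. Picard and M. Queyranne. On the structure of all minimum
cuts in a network and applications. \emph{Math. Program. Study} 13, 1980.
\bibitem{Queyranne} M. Queyranne. Minimizing symmetric submodular functions.
\emph{Math. Program.} 82, 1998.
\bibitem{Raghavan} P. Raghavan. Probabilistic construction of deterministic
algorithms: approximating packing integer programs.
\emph{J. Comput. System Sci.} 37, 1988.
\bibitem{WN} T. Watanabe and A. Nakamura. Edge-connectivity augmentation
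problems. \emph{J. Comput. System Sci.} 35, 1987.
\end{thebibliography}
\end{document}
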